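\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{ques}[theo]{Question}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{On unfriendly bipartitions of countable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\flushleft\large\bf Abstract:}
Every finite graph $G$ has a bipartite spanning subgraph $H$ with $d_H(v)\ge d_G(v)/2$ for all $v\in V(G)$. The Unfriendly Partition Conjecture asserts that the same holds for every countable graph. We disprove this conjecture with a graph in which every vertex has degree $7$ or infinite degree. We also determine the correct bound: every countable graph $G$ has a bipartite spanning subgraph $H$ with $d_H(v)\ge d_G(v)/3$ for all $v\in V(G)$, and $1/3$ cannot be replaced by a larger constant, even if an additive error is allowed.

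\begin{flushleft}
\textbf{Keywords:} bipartition; unfriendly partition; countable graph; degree constraint
\end{flushleft}
\textbf{AMS classification}: 05C07, 05C63, 05C70

\section{Introduction}

All graphs in this paper are simple. We write $d_G(v)$ for the degree of a vertex $v$ in a graph $G$. In a countable graph this is a nonnegative integer or $\infty$, and we adopt the convention that $\infty/2=\infty/3=\infty$. A {\it coloring} of $G$ is a map $c:V(G)\to\{1,-1\}$. Two vertices are {\it opposite} if their colors differ, and an edge is {\it bichromatic} if its ends are opposite. The bichromatic edges form a bipartite spanning subgraph of $G$, and every bipartite spanning subgraph is contained in one of this form.

If $G$ is finite and $H$ is a bipartite spanning subgraph with as many edges as possible, then
\begin{equation}\label{eq:half}
d_H(v)\ge d_G(v)/2 \text{~~~ for all~} v\in V(G).
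\end{equation}
A bipartition satisfying \eqref{eq:half} is called {\it unfriendly}. A basic problem is to decide how much of \eqref{eq:half} survives when one can no longer take a maximum cut.

One such situation arises when the two parts must differ in size by at most one. Bollob\'as and Scott \cite{BS} conjectured that $d_H(v)\ge (d_G(v)-1)/2$ can still be achieved. Ji, Ma, Yan and Yu \cite{JMYY} found counterexamples, and proposed the bound $(d_G(v)-C)/2$ for some absolute constant $C$. Ma and Wu \cite{MW} proved the bound $(1/4-o(1))d_G(v)$.

The subject of this paper is an older instance of the same problem, in which the parts are unrestricted but the graph is infinite. Cowan and Emerson (see \cite{AMP}) conjectured that every graph has an unfriendly bipartition. Shelah and Milner \cite{SM} gave uncountable counterexamples in 1990. The countable case is known as the Unfriendly Partition Conjecture; see \cite[Chapter 8]{Di}.

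\begin{conj}\label{conj:UPC}
Every countable graph has an unfriendly bipartition.
\end{conj}

By compactness, Conjecture~\ref{conj:UPC} holds when all degrees are finite. Aharoni, Milner and Prikry \cite{AMP} proved it for graphs with finitely many vertices of infinite degree. It was proved for rayless graphs by Bruhn, Diestel, Georgakopoulos and Spr\"ussel \cite{BDGS}, and for graphs with no subdivision of an infinite clique by Berger \cite{Be}. Aurichi and Real \cite{AR} proved it when no ray contains both infinitely many vertices of finite degree and infinitely many of infinite degree. To our knowledge, the general case has remained open. We show that the conjecture is false.

\begin{theo}\label{thm:counter}
For every integer $k\ge 2$ there is a countable graph $G$, with all degrees in $\{3k+1,\infty\}$, such that for every bipartite spanning subgraph $H$ of $G$ some vertex $v$ satisfies
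$$d_G(v)=3k+1 \text{~ and~ } d_H(v)\le k+1,\qquad\text{or}\qquad d_G(v)=\infty \text{~ and~ } d_H(v)<\infty.$$
Moreover, the vertices of infinite degree form an independent set, and the other vertices induce a forest whose components are finite.
\end{theo}

\noindent The case $k=2$ disproves Conjecture~\ref{conj:UPC}. Taking $k$ large shows that, for countable graphs, the bound $(d_G(v)-C)/2$ fails for every $C$ even without a condition on the sizes of the parts. Our graphs are $3$-colorable, whereas bipartite graphs trivially satisfy \eqref{eq:half}.

It is known that three parts suffice: every graph has a partition into three sets such that each vertex has at least as many neighbors outside its own set as inside it \cite{SM}. Haslegrave \cite{Ha} proved the list version of this statement for countable graphs. By Theorem~\ref{thm:counter}, the number three is optimal in both results for countable graphs.

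\medskip

Our second result gives the correct replacement for \eqref{eq:half}. We know of no earlier bound of this kind with any positive constant.

\begin{theo}\label{thm:third}
Every countable graph $G$ has a bipartite spanning subgraph $H$ such that $d_H(v)\ge d_G(v)/3$ for all $v\in V(G)$.
\end{theo}

\noindent This bound is best possible. It gives $d_H(v)\ge k+1$ at vertices of degree $3k+1$, and Theorem~\ref{thm:counter} shows that $k+2$ cannot be guaranteed for any $k\ge 2$. In particular, no bound of the form $\alpha d_G(v)-C$ with $\alpha>1/3$ holds for all countable graphs.

\medskip

Section 2 contains the construction for Theorem~\ref{thm:counter}. In Section 3, which is independent of Section 2, we prove Theorem~\ref{thm:third} and close with a question.

\section{Unfriendly Partition Conjecture}

This section is devoted to Theorem~\ref{thm:counter}. We begin with an outline.

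Our graph contains two sequences of finite sets, $X_{0,1},X_{0,2},\dots$ and $X_{1,1},X_{1,2},\dots$, whose vertices have infinite degree. For each $n$ we attach a finite forest which scans these sets from level $n$ down to level $1$. At each set, the forest may {\it read} the set, and so learn approximately how it is colored. Alternatively, it may {\it override} the set, by forcing one color on all the neighbors that the set has in the forest. It then learns nothing about the set. If a set is overridden with the same color for all large $n$, and one of its vertices has that color, then this vertex has only finitely many opposite neighbors.

The forests make two incompatible demands. If the first sequence is eventually of one color, then the second should take that color. If the second is eventually of one color, then the first should take the other color. If neither sequence settles on a color, then the first should take color $1$. The difficulty is to find a violated demand without reading the sets that violate it. Scanning downwards makes this possible; the use of later terms to refute earlier ones is in the spirit of Yablo's paradox \cite{Ya}.

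We first describe the scanning rule. Since the forests can only read approximately, the rule has to be continuous. The indices $j$ below are taken modulo $4$. For $x=(x_0,x_1)\in[0,1]^2$, put
$$(\delta_0(x),\delta_1(x),\delta_2(x),\delta_3(x))=(1-x_0,\,1-x_1,\,x_0,\,x_1),$$
and put $(\sigma_0,\sigma_1,\sigma_2,\sigma_3)=(1,1,-1,-1)$. Later $x_i$ will be the proportion of vertices of color $1$ in a set of the $i$th sequence. Thus $\delta_j$ measures the deviation from the hypothesis that sequence $j \bmod 2$ has color $\sigma_j$.

A {\it state} is a vector $s=(s_0,s_1,s_2,s_3)\in[0,1]^4$, where $s_j$ records the evidence against hypothesis $j$. Define the following functions of $s$:
$$z_j=\max\{0,2s_j-1\},\qquad p_j=\min\{1-z_{j-1},\,z_j,\,z_{j+1}\},$$
$$u_0=u_2=p_0-p_2+\min\{z_0,z_1,z_2,z_3\},\qquad u_1=u_3=p_1-p_3 .$$
The value $u_i=0$ will mean that sequence $i$ is read, and $u_i=\pm1$ that it is overridden. Let $\phi(t)=\min\{1,\max\{t,3t-1/2\}\}$. Then $\phi(t)\ge\min\{t,1\}$ for all $t$, while $\phi(t)=t$ for $t\le 1/4$ and $\phi(t)=1$ for $t\ge 1/2$. Define a state $\Psi(s,x)$ by
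$$\Psi_j(s,x)=\phi\Big(s_j+\max\{0,\,1-4|u_j(s)|\}\cdot\delta_j(x)\Big).$$
Note that $\Psi(s,x)$ does not depend on $x_i$ when $|u_i(s)|\ge 1/4$. Given points $x(1),x(2),\dots$ of $[0,1]^2$ and a positive integer $n$, define states $s^n(n),\dots,s^n(0)$ by
\begin{equation}\label{eq:run}
s^n(n)=(0,0,0,0),\qquad s^n(m-1)=\Psi\big(s^n(m),x(m)\big) \quad (1\le m\le n).
\end{equation}

\begin{lem}\label{lem:scan}
For any points $x(1),x(2),\dots$ of $[0,1]^2$, there exist an index $j^*$ and an integer $m_0\ge1$ such that $\delta_{j^*}(x(m_0))>0$ and $u_{j^*}(s^n(m_0))=\sigma_{j^*}$ for all sufficiently large $n$.
\end{lem}

\begin{proof}
Let $T$ be the set of indices $j$ with $\sum_m\delta_j(x(m))<\infty$. Since $\delta_j+\delta_{j+2}=1$, the set $T$ does not contain both $j$ and $j+2$. If $T=\emptyset$, let $j^*=0$. Otherwise there is a unique $t\in T$ with $t+1\notin T$, and we let $j^*=t+1$. In both cases $j^*\notin T$. Hence we can choose $m_0\ge 1$ such that $\delta_{j^*}(x(m_0))>0$ and
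$$\sum_{m>m_0}\delta_j(x(m))\le 1/4 \text{~~~ for all~} j\in T.$$
Next choose $m_0<m_1<\dots<m_9$ such that, for $1\le r\le 9$,
\begin{equation}\label{eq:long}
\sum_{m_{r-1}<m\le m_r}\delta_j(x(m))\ge 1 \text{~~~ for all~} j\notin T.
\end{equation}
Fix $n\ge m_9$, and write $s(m)=s^n(m)$ and $z_j(m)=z_j(s(m))$.

Let $j\in T$. Since $\phi$ is the identity on $[0,1/4]$, downward induction gives $s_j(m)\le\sum_{\ell>m}\delta_j(x(\ell))\le 1/4$ for $m_0\le m\le n$. Thus
\begin{equation}\label{eq:true}
z_j(m)=0 \text{~~~ for all~} j\in T \text{~and~} m_0\le m\le n.
\end{equation}

For any $j$, if $z_j(m)>0$ then $z_j(\ell)=1$ for all $\ell<m$. So each $z_j(m)$ changes at most twice as $m$ decreases, and it lies strictly between $0$ and $1$ for at most one $m$. It follows that, for some $r$, the vector $(z_0(m),\dots,z_3(m))$ is constant for $m_{r-1}\le m\le m_r$, and its entries are $0$ or $1$. Let $S$ be the set of indices of its zero entries. By \eqref{eq:true}, $T\subseteq S$. The values $p_j$ and $u_j$ are also constant on this interval, and
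\begin{equation}\label{eq:tested}
\text{if $j\in S$ and $u_j=0$ on this interval, then $j\in T$.}
\end{equation}
Indeed, for such $j$ we have $s_j\le 1/2$ throughout the interval, so $s_j(m-1)\ge s_j(m)+\delta_j(x(m))$ for $m_{r-1}<m\le m_r$. By \eqref{eq:long}, this is impossible if $j\notin T$.

Suppose that $S$ contains both $j$ and $j+2$ for some $j$. Then $S$ contains one of any two consecutive indices, so $p_0,\dots,p_3$ and $u_0,\dots,u_3$ all vanish on the interval. Now \eqref{eq:tested} gives $j,j+2\in T$, a contradiction. This leaves two cases.

\medskip

Case 1. $S=\emptyset$.

Then $T=\emptyset$ and $j^*=0$. We have $z_j(m_0)=1$ for all $j$, so $u_0(s(m_0))=1=\sigma_0$.

\medskip

Case 2. $S=\{t\}$ or $S=\{t-1,t\}$ for some $t$.

On the interval we have $z_t=0$ and $z_{t+1}=1$. Hence $p_t=p_{t+2}=0$ and $u_t=0$ there. By \eqref{eq:tested}, $t\in T$. Since $t+1\notin S$, we have $t+1\notin T$, and so $j^*=t+1$. Now $z_t(m_0)=0$ by \eqref{eq:true}, and $z_{t+1}(m_0)=z_{t+2}(m_0)=1$ because $t+1,t+2\notin S$. Therefore, in the state $s(m_0)$ we have $p_{t+1}=1$, $p_{t+3}=0$ and $\min_j z_j=0$. Thus $u_{t+1}(s(m_0))=\sigma_{t+1}$.
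\end{proof}

We next explain how trees can carry out computations. Fix $k\ge2$. Call a coloring of a graph {\it good} if every vertex of degree $3k+1$ has at least $k+2$ opposite neighbors and every vertex of infinite degree has infinitely many. In a good coloring,
\begin{equation}\label{eq:forced}
\text{a vertex of degree $3k+1$ with $2k$ neighbors of color $\sigma$ has color $-\sigma$.}
\end{equation}

Let $N$ be a set of vertices. We define {\it formulas} over $N$ recursively. Every $k$-subset of $N$ is a formula. If $f_1,f_2,f_3$ are formulas, and those among them that are $k$-subsets of $N$ are pairwise disjoint, then the triple $[f_1,f_2,f_3]$ is a formula, which we call a {\it gate}.

A {\it copy} of the gate $[f_1,f_2,f_3]$ is built from a new vertex $v$, its {\it top}, as follows. For each $\ell\in\{1,2,3\}$, if $f_\ell$ is a $k$-subset of $N$ then join $v$ to its $k$ vertices. If $f_\ell$ is a gate, then build $k$ new copies of $f_\ell$ and join $v$ to their tops. The new vertices of a copy induce a finite tree. Each of them has degree $3k+1$, except for the top, which has degree $3k$. Whenever we add a copy to a graph, we will give its top exactly one more neighbor.

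A coloring of $N$ gives some formulas a {\it value} in $\{1,-1\}$. A $k$-subset of $N$ has value $\sigma$ if all its vertices have color $\sigma$. A gate $[f_1,f_2,f_3]$ has value $-\sigma$ if at least two of $f_1,f_2,f_3$ have value $\sigma$. In all other cases the value is undefined. The following lemma is immediate from \eqref{eq:forced}, by induction on the gate.

\begin{lem}\label{lem:value}
In a good coloring, the top of every copy of a gate with value $\sigma$ has color $\sigma$.
\end{lem}

Fix disjoint $k$-subsets $K_1,K_2,K_3$ of $N$, and consider only colorings in which all their vertices have color $1$. Then $\bot=[K_1,K_2,K_3]$ has value $-1$ and $\top=[\bot,\bot,\bot]$ has value $1$. For gates $f$ and $f'$, put
$$\neg f=[f,f,f],\qquad f\wedge f'=\neg[f,f',\bot],\qquad f\vee f'=\neg[f,f',\top].$$
If $f$ has value $\sigma$, then $\neg f$ has value $-\sigma$. The gate $f\wedge f'$ has value $1$ if both $f$ and $f'$ have value $1$, and it has value $-1$ if at least one of them has value $-1$. The same holds for $f\vee f'$ with $1$ and $-1$ exchanged.

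Given gates $f_1,\dots,f_r$ and a coloring of $N$, call $\omega\in\{1,-1\}^r$ {\it consistent} if $\omega_\ell$ equals the value of $f_\ell$ whenever that value is defined. The next lemma is Huffman's construction of hazard-free circuits \cite{Hu}; we include the proof.

\begin{lem}\label{lem:huffman}
For any gates $f_1,\dots,f_r$ and any function $h:\{1,-1\}^r\to\{1,-1\}$, there is a gate $f$, built from $f_1,\dots,f_r,\top,\bot$ by $\neg,\wedge,\vee$, with the following property. For every coloring of $N$ as above, if $h(\omega)=\sigma$ for all consistent $\omega$, then $f$ has value $\sigma$.
\end{lem}

\begin{proof}
Associate with each subcube of $\{1,-1\}^r$ the conjunction of the gates $f_\ell$ for which $\omega_\ell$ is fixed to $1$ and the gates $\neg f_\ell$ for which $\omega_\ell$ is fixed to $-1$. Let $f$ be the disjunction of these conjunctions over all subcubes on which $h$ is identically $1$. An empty conjunction is $\top$ and an empty disjunction is $\bot$.

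The consistent vectors form a subcube $Q$. If $h=1$ on $Q$, then the conjunction associated with $Q$ occurs in $f$ and has value $1$, so $f$ has value $1$. Suppose that $h=-1$ on $Q$. Then every subcube used in $f$ is disjoint from $Q$, so it fixes some $\omega_\ell$ to the negative of the value of $f_\ell$. Hence every conjunction in $f$ has value $-1$, and so does $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
The maps $\Psi$, $u_0$ and $u_1$ are Lipschitz. Let $\Lambda\ge1$ be an integer that is a Lipschitz constant for all three in the maximum norm $\|\cdot\|$.

Start with a set $R$ of $6k-1$ vertices and one further vertex $w$. For each $3k$-subset $K$ of $R$ we perform the following construction. The constructions for different sets $K$ share no vertices outside $R\cup\{w\}$.

Split $K$ into $k$-sets $K_1,K_2,K_3$. Take disjoint sets $X_{i,m}$ of new vertices, for $i\in\{0,1\}$ and $m\ge1$, with $|X_{i,m}|=10k\Lambda^m$. Let $N$ be the union of $K$ and all the sets $X_{i,m}$. For $1\le m\le n$, $i\in\{0,1\}$ and each $k$-subset $L$ of $X_{i,m}$, we will define a gate $P(n,m,i,L)$ over $N$, called a {\it port} of {\it stage} $n$ and {\it level} $m$.

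Fix $n$. We define the ports of stage $n$ by downward recursion on $m$. Suppose that those of levels $m+1,\dots,n$ have been defined, and let $\omega$ assign a sign to each of them. For $m<\ell\le n$ and $i\in\{0,1\}$, let $Y$ be a largest subset of $X_{i,\ell}$ such that
$$\omega(P(n,\ell,i,L))=-1 \text{~~~ for every $k$-subset $L$ of $Y$},$$
and put $\hat x_i(\ell)=|Y|/|X_{i,\ell}|$. Let $\hat s(m)$ be the state at level $m$ given by \eqref{eq:run} with $\hat x$ in place of $x$. It is a function of $\omega$. For $i\in\{0,1\}$, apply Lemma~\ref{lem:huffman} to these ports twice:
\begin{itemize}
\item let $C(n,m,i)$ be the gate for the function of $\omega$ that equals $1$ exactly when $u_i(\hat s(m))>-1/2$;
\item let $C'(n,m,i)$ be the gate for the function of $\omega$ that equals $1$ exactly when $u_i(\hat s(m))>1/2$.
\end{itemize}
Now define
$$P(n,m,i,L)=[\,L,\ C(n,m,i),\ C'(n,m,i)\,].$$
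For every port of every stage, add a new copy of it to the graph and join its top to $w$. This completes the construction of $G$.

The graph $G$ is countable. The vertices of $R$, the vertex $w$ and the vertices of the sets $X_{i,m}$ have infinite degree and form an independent set. All other vertices have degree $3k+1$ and induce a forest with finite components. For each $K$, each stage contributes finitely many vertices. The neighbors of a vertex of $X_{i,m}$ that are contributed by stage $n$ are tops of copies of the ports $P(n,m,i,L)$. Here we include the copies that lie inside copies of other ports.

It remains to show that $G$ has no good coloring. Suppose that it has one. Some $3k$-subset $K$ of $R$ is monochromatic, and by symmetry we may assume that its color is $1$. From now on we consider only the construction for this $K$. Let $x_i(m)$ be the proportion of vertices of color $1$ in $X_{i,m}$, and define $s^n(m)$ by \eqref{eq:run}.

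\bigskip

{\noindent\bf Claim.} Let $0\le m\le n$. For every consistent assignment $\omega$ to the ports of stage $n$, we have $\|\hat s(m)-s^n(m)\|\le\Lambda^{-m}/10$.

\begin{proof}[Proof of the Claim.]
We use downward induction on $m$. For $m=n$ both states are zero. Assume that the assertion holds for some $m\ge1$. Then
\begin{equation}\label{eq:close}
|u_i(\hat s(m))-u_i(s^n(m))|\le 1/10
\end{equation}
for $i\in\{0,1\}$ and every consistent $\omega$. Fix $i$.

Suppose first that $|u_i(s^n(m))|<2/5$. By \eqref{eq:close} and Lemma~\ref{lem:huffman}, $C(n,m,i)$ has value $1$ and $C'(n,m,i)$ has value $-1$. So $P(n,m,i,L)$ has value $-\sigma$ whenever all vertices of $L$ have color $\sigma$. Let $\omega$ be consistent. Then the set of vertices of color $1$ in $X_{i,m}$ satisfies the condition imposed on $Y$ in the definition of $\hat x_i(m)$. Also, any set satisfying that condition has fewer than $k$ vertices of color $-1$. Hence
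$$|\hat x_i(m)-x_i(m)|\le k/|X_{i,m}|=\Lambda^{-m}/10 .$$

Now suppose that $|u_i(s^n(m))|\ge2/5$. Then $|u_i(\hat s(m))|>1/4$ by \eqref{eq:close}. So replacing $\hat x_i(m)$ by $x_i(m)$ does not change $\Psi(\hat s(m),\hat x(m))$.

Thus $\hat s(m-1)=\Psi(\hat s(m),y)$ for some $y\in[0,1]^2$ with $\|y-x(m)\|\le\Lambda^{-m}/10$. The Lipschitz bound for $\Psi$ now gives the assertion for $m-1$.
\end{proof}

Let $j^*$ and $m_0$ be given by Lemma~\ref{lem:scan}. Put $\sigma=\sigma_{j^*}$, and let $i\in\{0,1\}$ have the parity of $j^*$. Since $\delta_{j^*}(x(m_0))>0$, some vertex $v\in X_{i,m_0}$ has color $-\sigma$.

For all large $n$ we have $u_i(s^n(m_0))=\sigma$. By the Claim, $|u_i(\hat s(m_0))-\sigma|\le1/10$ for every consistent $\omega$. So both $C(n,m_0,i)$ and $C'(n,m_0,i)$ have value $\sigma$, and every port $P(n,m_0,i,L)$ has value $-\sigma$. By Lemma~\ref{lem:value}, all neighbors of $v$ contributed by stage $n$ have color $-\sigma$.

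Therefore the opposite neighbors of $v$ come from finitely many stages, and there are only finitely many of them. Since $v$ has infinite degree, the coloring is not good, a contradiction.
\end{proof}

\section{The optimal bound for countable graphs}

We now prove Theorem~\ref{thm:third}. Throughout this section $G$ is a countable graph and $d(v)=d_G(v)$. As in the work of Aharoni, Milner and Prikry \cite{AMP}, we use compactness together with colorings that cannot be improved much by finite changes. The constant $1/3$ arises from comparing two such colorings: if they are chosen to disagree as much as possible, then each vertex of finite degree on which they agree has a third of its neighbors opposite to it in both.

Call a coloring of a set $D\subseteq V(G)$ {\it supported} if every $v\in D$ has at least $d(v)/3$ opposite neighbors in $D$. We need a supported coloring of $V(G)$. The union of a chain of supported colorings is supported. So by Zorn's lemma there is a maximal one; fix it, and let $D$ be its domain. From now on, all colorings of $G$ are assumed to extend this coloring of $D$. They form a compact space in the product topology.

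Let $F$ and $I$ be the sets of vertices outside $D$ of finite and of infinite degree, respectively. By maximality, every vertex of $I$ has only finitely many neighbors in $D$.

For a finite set $W\subseteq F$ and a coloring $c$, let $c^W$ be obtained from $c$ by changing the colors of all vertices in $W$. Put
$$\vol(W)=\sum_{v\in W}d(v),\qquad \gamma_c(W)=\sum_{u\in W,\ v\notin W,\ uv\in E(G)}c(u)c(v).$$
Then $\gamma_c(W)$ is the net number of bichromatic edges gained by passing from $c$ to $c^W$. For $\eta\ge0$, let $w_\eta(W)=\vol(W)/3+\eta|W|$. We say that $c$ is {\it $\eta$-stable} if
$$\gamma_c(W)\le w_\eta(W) \text{~~~ for every finite~} W\subseteq F.$$
Both sides are additive over the components of $G[W]$, so it suffices to check connected sets $W$. We record three facts.
\begin{itemize}
\item[$(i)$] The $\eta$-stable colorings form a closed set, since each inequality involves only finitely many vertices.
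\item[$(ii)$] Every coloring of $I$ extends to a $0$-stable coloring. To see this, take finite sets $F_1\subseteq F_2\subseteq\cdots$ with union $F$. For each $n$, color $F\setminus F_n$ arbitrarily, and color $F_n$ so as to maximize the number of bichromatic edges meeting $F_n$. Any limit point of these colorings is $0$-stable.
\item[$(iii)$] In a $(1/2)$-stable coloring, every $v\in F$ has at least $d(v)/3$ opposite neighbors. Indeed, if it has $a$ of them, then $d(v)-2a\le d(v)/3+1/2$. So $3a\ge d(v)-3/4$, and $3a\ge d(v)$ by integrality.
\end{itemize}

The maximality of $D$ is used again in the following lemma.

\begin{lem}\label{lem:prune}
Let $c$ be a coloring, let $J\subseteq I$ be finite, and let $S\subseteq F$. Suppose that every finite $W\subseteq S$ is joined to $(S\setminus W)\cup J\cup D$ by at least $\vol(W)/3$ bichromatic edges. Then $S$ is finite.
\end{lem}

\begin{proof}
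Let $J'$ be the set of vertices of $J$ with infinitely many opposite neighbors in $S$. The number $m$ of bichromatic edges between $J\setminus J'$ and $S$ is finite. Starting with $S'=S$, repeatedly delete from $S'$ a vertex $v$ that has fewer than $d(v)/3$ opposite neighbors in $S'\cup J'\cup D$.

Let $W$ be the set of the first $t$ deleted vertices. Each $v\in W$ has at most $(d(v)-1)/3$ opposite neighbors in $(S\setminus W)\cup J'\cup D$. By assumption,
$$\vol(W)/3\le(\vol(W)-t)/3+m,$$
so $t\le3m$. Hence the process stops, and $S\setminus S'$ is finite. The restriction of $c$ to $S'\cup J'\cup D$ is then supported. By maximality $S'=\emptyset$, so $S$ is finite.
\end{proof}

\begin{lem}\label{lem:pair}
Let $\eta\ge0$ be rational, let $J\subseteq I$ be finite, let $Y\subseteq F$ be infinite, and let $\sigma\in\{1,-1\}$. Let $b_1,b_2$ be $\eta$-stable colorings that agree on $J$ and disagree at every vertex of $I\setminus J$. Then there exist $\ell\in\{1,2\}$ and a finite set $Z\subseteq F$ such that $b_\ell^Z$ is $\eta$-stable and gives color $\sigma$ to some vertex of $Y$.
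\end{lem}

\begin{proof}
Suppose not. Take finite sets $F_1\subseteq F_2\subseteq\cdots$ with union $F$, and fix $n$. For finite sets $Z_1,Z_2\subseteq F$, write $c_\ell=b_\ell^{Z_\ell}$ and consider
$$\sum_{\ell=1}^2\Big(\gamma_{b_\ell}(Z_\ell)-w_\eta(Z_\ell\setminus F_n)\Big)+\frac13\vol\big(\{v\in F_n: c_1(v)\ne c_2(v)\}\big).$$
Since $b_1$ and $b_2$ are $\eta$-stable, this quantity is at most $2w_\eta(F_n)+\vol(F_n)/3$. Its values are rationals with a common denominator, so we may choose $Z_1,Z_2$ to maximize it.

Let $W\subseteq F$ be finite. Replacing $c_\ell$ by $c_\ell^W$ adds $\gamma_{c_\ell}(W)$ to the term $\gamma_{b_\ell}(Z_\ell)$, and decreases the sum of the other terms by at most $w_\eta(W)$. Hence $c_1$ and $c_2$ are $\eta$-stable. By our supposition, both give color $-\sigma$ to all of $Y$. If moreover $W\subseteq F_n$ and $c_1=c_2$ on $W$, then the replacement increases the sum of the other terms by $\vol(W)/3$. So in this case
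\begin{equation}\label{eq:held}
\gamma_{c_\ell}(W)\le-\vol(W)/3 \text{~~~ for~} \ell=1,2.
\end{equation}

Now let $n\to\infty$ along a subsequence on which both colorings converge, and denote the limits again by $c_1,c_2$. Let $S$ be the set of vertices of $F$ on which they agree. Then $Y\subseteq S$, and \eqref{eq:held} holds for every finite $W\subseteq S$.

Add the two inequalities in \eqref{eq:held}. An edge from $W$ to a vertex at which $c_1$ and $c_2$ disagree contributes zero to the sum. The remaining edges leaving $W$ go to $(S\setminus W)\cup J\cup D$. Each of them contributes $-2$ if it is bichromatic in $c_1$, and $2$ otherwise. So at least $\vol(W)/3$ of them are bichromatic in $c_1$. By Lemma~\ref{lem:prune}, $S$ is finite, contradicting $Y\subseteq S$.
\end{proof}

The next lemma makes this conclusion uniform, at the cost of a small increase in $\eta$.

\begin{lem}\label{lem:uniform}
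Let $0\le\eta<\eta'$ with $\eta$ rational, let $Y\subseteq F$ be infinite, and let $\sigma\in\{1,-1\}$. Let $q$ be a coloring of a finite set $J\subseteq I$. Then there exist an extension $q'$ of $q$ to a finite subset of $I$ and a finite set $Z\subseteq F$ with the following property. Every $\eta$-stable coloring that extends $q'$ can be changed inside $Z$ to an $\eta'$-stable coloring in which some vertex of $Y\cap Z$ has color $\sigma$.
\end{lem}

\begin{proof}
Take two extensions of $q$ to $I$ that disagree at every vertex of $I\setminus J$. By Lemma~\ref{lem:pair}, one of them, say $x$, has the following property. For every $\eta$-stable coloring $b$ extending $x$, there exist a finite set $Z_b\subseteq F$ and a vertex $y_b\in Y$ such that $b^{Z_b}$ is $\eta$-stable and gives color $\sigma$ to $y_b$.

Fix such a coloring $b$. We claim that $b$ has an open neighborhood $\mathcal O_b$ such that, for every $\eta$-stable $a\in\mathcal O_b$, the coloring $a'=a^{Z_b}$ is $\eta'$-stable and gives color $\sigma$ to $y_b$.

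Let $W\subseteq F$ be finite and connected. If $W$ contains no vertex of $Z_b$ and no neighbor of one, then $\gamma_{a'}(W)=\gamma_a(W)\le w_{\eta'}(W)$. If $|W|\ge 2\vol(Z_b)/(\eta'-\eta)$, then
$$\gamma_{a'}(W)\le\gamma_a(W)+2\vol(Z_b)\le w_{\eta'}(W).$$
Since $G[F]$ is locally finite, only finitely many sets $W$ remain. Let $\mathcal O_b$ consist of the colorings that agree with $b$ on these sets, on their neighbors, and at $y_b$. For $a\in\mathcal O_b$ and each remaining $W$, the value $\gamma_{a'}(W)$ is the same as for the $\eta$-stable coloring $b^{Z_b}$. This proves the claim.

The $\eta$-stable colorings extending $x$ form a compact set, so finitely many of the sets $\mathcal O_b$ cover it. Let $\mathcal O$ be their union, and let $Z$ be the union of the corresponding sets $Z_b\cup\{y_b\}$. The $\eta$-stable colorings outside $\mathcal O$ also form a compact set, and none of them extends $x$. Hence there is a finite restriction $q'$ of $x$, containing $q$, that none of them extends. Then $q'$ and $Z$ are as required.
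\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:third}]
If $I=\emptyset$, the result follows from $(ii)$ and $(iii)$. Otherwise, let $h_1,h_2,\dots$ be a sequence in which every vertex of $I$ occurs infinitely often. We construct colorings $q_0\subseteq q_1\subseteq\cdots$ of finite subsets of $I$, starting with $q_0=\emptyset$, and finite sets $Z_1,Z_2,\dots\subseteq F$.

At step $n$, first extend $q_{n-1}$ arbitrarily to $h_n$ if this vertex is not yet colored. Let $-\sigma$ be the color of $h_n$. Since $h_n$ has only finitely many neighbors in $D$, one of the following cases occurs.

\medskip

Case 1. $h_n$ has infinitely many neighbors in $I$.

Obtain $q_n$ by giving color $\sigma$ to an uncolored neighbor of $h_n$ in $I$, and put $Z_n=\emptyset$.

\medskip

Case 2. $h_n$ has finitely many neighbors in $I$ and infinitely many in $F$.

Let $Y_n$ be the set of neighbors of $h_n$ in $F\setminus(Z_1\cup\dots\cup Z_{n-1})$. Apply Lemma~\ref{lem:uniform} to the current coloring, with $Y=Y_n$, $\eta=2^{-n-1}$ and $\eta'=2^{-n}$. Let $q_n$ and $Z_n$ be the resulting coloring and set.

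\medskip

The union $x$ of the $q_n$ is a coloring of $I$. In it, every vertex to which Case 1 applies has infinitely many opposite neighbors.

Fix $r\ge 1$. By $(ii)$ there is a $0$-stable coloring extending $x$. For $n=r,r-1,\dots,1$ in this order, make the change inside $Z_n$ provided by Lemma~\ref{lem:uniform}, doing nothing if step $n$ was in Case 1. This is possible because the coloring extends $q_n$ and is $2^{-n-1}$-stable just before the change; afterwards it is $2^{-n}$-stable. In Case 2, the change gives $h_n$ an opposite neighbor in $Y_n\cap Z_n$. The subsequent changes take place inside $Z_1\cup\dots\cup Z_{n-1}$, so they do not affect this neighbor. We thus obtain a $(1/2)$-stable coloring $c_r$ extending $x$ in which $h_n$ has an opposite neighbor in $Y_n\cap Z_n$, for every step $n\le r$ in Case 2.

Let $c$ be a limit point of $c_1,c_2,\dots$. By $(i)$, $c$ is $(1/2)$-stable. Since the sets $Y_n\cap Z_n$ are finite, $h_n$ has an opposite neighbor in $Y_n\cap Z_n$ under $c$ for every step $n$ in Case 2. These sets are pairwise disjoint, so every vertex of $I$ has infinitely many opposite neighbors. Each $v\in F$ has at least $d(v)/3$ opposite neighbors by $(iii)$, and so does each $v\in D$ because the coloring of $D$ is supported. Hence the bichromatic edges of $c$ form the required subgraph $H$.
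\end{proof}

Since $\lceil d/3\rceil=\lceil d/2\rceil$ for $d\in\{0,1,2,4\}$, Theorem~\ref{thm:third} shows that Conjecture~\ref{conj:UPC} holds for graphs whose finite degrees all lie in this set. By Theorem~\ref{thm:counter}, it fails once degree $7$ is allowed. Our arguments do not decide the remaining small degrees.

\begin{ques}
Does every countable graph whose finite degrees are at most $6$ have an unfriendly bipartition? Is this true at least when the finite degrees are at most $3$?
\end{ques}

\end{document}
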